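\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bell}{\mathit{bell}}

\title{One Bell Measurement versus Classical Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exponential separations between quantum and classical communication complexity have been proved for weaker and weaker quantum models. For Boolean functions, and against interactive classical protocols, the known separations use one of two resources: either a player receives qubits and applies an input-dependent operation to them, or the players share entanglement. Without both resources, separations were known only for relations~\cite{G20,GGJL}.

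We show that neither resource is needed. In our protocols Alice and Bob send unentangled quantum states, once, to a referee who has no input. They keep no quantum system. The referee performs a fixed Bell measurement and announces the outcome, and everything after that is classical. We obtain the following separations.

{\bf Partial Functions:} There is a partial Boolean function that is computed with constant advantage by a single Bell measurement on two $\log N$-qubit states, followed by one classical bit from each player. Its randomized communication complexity, with any number of rounds, is $\Omega(N^{1/3})$. For the \textsc{xor} of $k$ copies, classical protocols of cost $d$ have advantage at most $O\big((d+k\log N)^3/N\big)^{k/2}$.

{\bf Total Functions:} With one more classical round, $\mathrm{polylog}(N)$ communication suffices for a total Boolean function on $\mathrm{poly}(N)$ bits whose randomized communication complexity is $\Omega(N^{1/3})$.

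Both results follow from one theorem about rectangles, which we prove by continuing the correlation between two Gaussian vectors to complex values. We do not settle whether the classical reply can also be removed.
\end{abstract}

\section{Introduction}

Girish, Raz and Zhan~\cite{GRZ}, following~\cite{G16,GRT}, gave a partial Boolean function that has a quantum simultaneous-message protocol of polylogarithmic cost, and on which interactive classical protocols of small polynomial cost have quasipolynomially small advantage. Their quantum protocol relies on EPR pairs shared by Alice and Bob. The EPR pairs let the two players write their inputs $x,y\in\{-1,1\}^N$ onto the same superposition, so that the referee obtains the state $\sum_i x_iy_i|i\rangle$.

Suppose instead that the players send $\sum_i x_i|i\rangle$ and $\sum_j y_j|j\rangle$ separately. By measuring $i+j$, the referee obtains $\sum_i x_iy_{i+s}|i\rangle$ for a random shift $s$ that he does not control. The shift destroys the Forrelation structure, which is why entanglement is used in these works.

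In this work we keep the shift. The referee completes his measurement to a Bell measurement, and the outcome is used as an address into two tables, one held by each player. The value of the function is encoded in the correlation between the product of the two tables and the distribution of the address. We show that classical players cannot detect this correlation.

\subsection{Communication Complexity}

Raz~\cite{R99} proved the first exponential separation between bounded-error quantum and classical communication, using a two-way quantum protocol. Gavinsky et al.~\cite{GKKRW}, building on~\cite{BJK}, separated the one-way models with a partial function. Klartag and Regev~\cite{KR} showed that one quantum message can be exponentially stronger than classical interaction, and a tight bound for their problem was recently given by Wang~\cite{W26}. Gavinsky~\cite{G16} weakened the quantum side to simultaneous messages with shared entanglement. The players were made efficient in~\cite{GRT}, and the classical advantage was made small in~\cite{GRZ}.

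Less is known when the players are unentangled and only send qubits. Such protocols can be exponentially stronger than classical \emph{simultaneous} protocols~\cite{BCWW,G19}, and quadratically stronger than classical \emph{one-way} protocols~\cite{G26b}. Against \emph{interactive} protocols, Gavinsky~\cite{G20} and G\"o\"os, Gur, Jain and Li~\cite{GGJL} proved exponential separations for relations, where each input has many correct answers.

\subsubsection*{Our Result:}

We call a protocol \emph{prepare-and-send} if it has the following form. In the first round, each player prepares a quantum state that depends on her or his input and sends all of it to a referee. The referee, who has no input, measures the two states. In each later round the referee broadcasts a classical message, and the players reply classically and simultaneously. The players never receive, store or measure a qubit, and no two parties are entangled at any time. This is the layout used in measurement-device-independent key distribution~\cite{LCQ}.

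We give a partial Boolean function that has a two-round prepare-and-send protocol of cost $O(\log N)$ and randomized communication complexity $\Omega(N^{1/3})$. Here $N$ is the dimension of the states, and the input length is $\Theta(N^2)$. To our knowledge, this is the first exponential separation from interactive classical communication, for a Boolean function, in which the players neither share entanglement nor receive quantum messages.

The separation keeps the additional features of~\cite{GRT,GRZ}. The players are efficient: in each run a player makes one quantum query and one classical query to the input, and the referee applies a Clifford circuit of depth two. By taking the \textsc{xor} of $\mathrm{polylog}(N)$ copies, we make the classical advantage quasipolynomially small.

One-round prepare-and-send protocols are exactly quantum simultaneous-message protocols without entanglement. Whether these can be exponentially stronger than classical interaction for a Boolean function remains open. Our result falls short of this by one classical round, in which each player sends $O(1)$ bits.

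\subsubsection*{Related Work:}

Two relaxations of our model lead back to known results. If the players may keep quantum systems that are entangled with their messages, the referee can create EPR pairs between them by entanglement swapping. If they may send fresh quantum states for about $\log N$ adaptive rounds, the gate teleportation procedure of Dalzell et al.~\cite{DGH} lets the referee query their inputs in superposition, and hence solve the problem of~\cite{GRT}. Neither approach applies to players who act quantumly only once.

Adding a table of answers to the input is a familiar way to pass from a search problem to a decision problem. Examples are the step from Hidden Matching to its Boolean version~\cite{BJK,GKKRW}, and the pair Fourier Fishing and Fourier Checking~\cite{A10}. Our problem is a decision analogue of a shifted Fourier Fishing problem; see~\cite{ADGG} for Fourier Fishing in communication complexity. Our table is much longer than the strings that determine it, so we split it into two shares, each of which is uniformly random.

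\subsection{Total Functions}

Gavinsky~\cite{G26a} recently proved the first exponential separation for a total function, with a protocol of two quantum messages, and Le Gall~\cite{L26} generalized and strengthened it. Their method combines cheat sheets~\cite{ABK,ABB} with fully linear PCPs~\cite{BBCGI}. Applying this method to our function, we obtain a total function that has a three-round prepare-and-send protocol of polylogarithmic cost and requires polynomial classical communication. The lower bound is a short consequence of our main theorem, and we give it in full.

\subsection{The Main Theorem}

Let $N=2^n$. For $w=(s,t)\in\F_2^n\times\F_2^n$ and $x,y\in\R^N$, let
\[ g_w(x,y):=\frac{1}{\sqrt N}\sum_{i\in\F_2^n}(-1)^{\langle t,i\rangle}x_i\,y_{i+s}. \]
For $x,y\in\{-1,1\}^N$, the Bell measurement of the two phase states has outcome $w$ with probability $g_w(x,y)^2/N^2$. Alice also holds a table $a\in\{-1,1\}^{N^2}$, and Bob holds a table $b\in\{-1,1\}^{N^2}$. The {\bf Bell Lookup Problem} is to find the sign of
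\[ \bell(x,a,y,b):=\frac1{N^2}\sum_w g_w(x,y)^2\,a_wb_w, \]
given that its absolute value is at least $1/20$.

\medskip
{\it {\bf Main Theorem} (Informal) For every $\sigma\in\{-1,1\}^k$ there is a distribution $\mu_\sigma$ on $k$ instances, whose answers are $\sigma$ with very high probability, such that the following holds. Let $R$ be a rectangle whose measure under the uniform distribution is $\rho\ge 2^{-c}$, where $c\ll N^{1/3}$. Regard $\mu_\sigma(R)$ as a function of $\sigma$. Then its Fourier mass at levels $r$ and above is at most $O(c^3/N)^{r/2}\cdot\rho+O(2^{-c})$.}
\medskip

The case $r=1$ says that a large rectangle reveals almost nothing about the answers. The case $r=k$ bounds the advantage in computing their \textsc{xor}.

\subsection{Overview of the Proof of the Main Theorem}

We take $k=1$. The strings $x,y$ are the signs of independent Gaussian vectors $X,Y$. The table $a$ is uniform, and each product $a_wb_w$ is an independent bit with mean $\sigma h(g_w(X,Y))$. Here $h$ is a bounded even function that has mean zero under the Gaussian measure and is positively correlated with the square function. So likely outcomes lean towards $\sigma$, while the table as a whole is nearly balanced.

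\subsubsection*{Expanding in the Tables:}

We expand the measure of a rectangle in the Fourier basis of the tables. There is one term for each set $S$ of outcomes, of the form
\[ \E\Big[f_1(X)f_2(Y)\prod_{w\in S}h(g_w(X,Y))\Big]. \]
As in~\cite{KR,GRT,GRZ}, hypercontractivity controls the total weight at each level. It therefore suffices to gain a factor of about $1/\sqrt N$ for \emph{each} element of $S$. In~\cite{GRZ} a gain of this kind comes from running one random walk for each independent copy. That is not available here, since all $N^2$ quantities $g_w$ are functions of the same $2N$ variables.

\subsubsection*{Complex Correlations:}

We consider instead the generating function
\[ \Psi(\lambda):=\E\Big[f_1(X)f_2(Y)\prod_{w\in S}e^{\lambda_wg_w(X,Y)-\lambda_w^2/2}\Big],\qquad \lambda\in\C^S. \]
For real $\lambda$, the product is close to the density of two weakly correlated Gaussian vectors. Using Mehler's formula, we show that $\Psi$ stays bounded for complex $\lambda$ up to a radius $L$ of about $N^{1/4}$. We choose $h$ to be a constant minus a cosine, so that the term we want is a second difference of $\Psi$ in every variable, at the points $0,\pm\mathrm i$. By Cauchy's formula, each second difference gains a factor of about $L^{-2}$.

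\subsection{Organization of the Paper}

Section~2 defines the problem and the hard distributions, and Section~3 states the results. Section~4 proves the bound for complex correlations, and Section~5 applies it to a single set of outcomes. Section~6 proves the main theorem, and Section~7 derives the separations. The appendix shows that the hard distributions satisfy the promise.

\section{Preliminaries}

Throughout, $N=2^n$ is sufficiently large, and coordinates of $\R^N$ are indexed by $\F_2^n$. We write $|v|$ for the Euclidean norm and $\gamma_D$ for the standard Gaussian measure on $\R^D$. For a complex matrix $\Lambda$, the operator and Frobenius norms are $\|\Lambda\|$ and $\|\Lambda\|_F$, and $\Lambda^T$ is the transpose \emph{without} conjugation. Norms $\|f\|_p$ of functions are taken with respect to the uniform measure, the Gaussian measure, or their product.

Randomized protocols may use public coins and any number of rounds. A deterministic protocol of cost $d$ partitions the inputs into at most $2^d$ rectangles, on each of which its output is constant. The cost of a prepare-and-send protocol is the total number of bits and qubits sent. Unless stated otherwise, protocols may err with probability $1/3$.

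\paragraph*{Hypercontractivity}
For $f$ on the Boolean cube, let $f^{=j}$ be the degree-$j$ part of its Fourier expansion. For $f\in L^2(\gamma_D)$, let $f^{=j}$ be the degree-$j$ part of its Hermite expansion. In both cases, the hypercontractive inequality~\cite[Chapters 9 and 11]{OD} gives
\begin{equation}\label{eq:hyper}
\|f^{=j}\|_2\le (p-1)^{-j/2}\|f\|_p\qquad\text{for }1<p\le2.
\end{equation}
This also holds for complex-valued $f$, because the noise operator satisfies $|T_\rho f|\le T_\rho|f|$.

\paragraph*{Mehler's Formula}
The part $f^{=j}$ of $f\in L^2(\gamma_D)$ is identified, linearly, with a symmetric tensor $f^{[j]}\in(\C^D)^{\otimes j}$ of Euclidean norm $\|f^{=j}\|_2$. Let $X,Y$ be jointly Gaussian, each distributed as $\gamma_D$, with $\E[XY^T]=\Gamma$. Then, for $f_1,f_2\in L^2(\gamma_D)$ (see~\cite[Chapter 4]{J}),
\begin{equation}\label{eq:mehler}
\E[f_1(X)f_2(Y)]=\sum_{j\ge0}\big(f_1^{[j]}\big)^T\,\Gamma^{\otimes j}\,f_2^{[j]}.
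\end{equation}

\paragraph*{Gaussian Concentration}
For all constants $p_0,\delta>0$, if $\mathcal G\subseteq\R^D$ has $\gamma_D(\mathcal G)\ge p_0$, then a sample from $\gamma_D$ is within distance $\delta\sqrt D$ of a point of $\mathcal G$ with probability $1-e^{-\Omega(D)}$. This follows from the Gaussian isoperimetric inequality~\cite{Led}.

\subsection{The Bell Lookup Problem}

For $w=(s,t)$, let $W_w$ be the signed permutation matrix whose $(i,i+s)$ entry is $(-1)^{\langle t,i\rangle}$. Then $g_w(x,y)=x^TW_wy/\sqrt N$. The $N^2$ matrices $W_w/\sqrt N$ form an orthonormal basis of $\R^{N\times N}$, and the numbers $g_w(x,y)$ are the coefficients of $xy^T$ in this basis. Hence
\begin{equation}\label{eq:parseval}
\sum_wg_w(x,y)^2=|x|^2|y|^2,\qquad \sum_w\big(g_w(x,y)-g_w(x',y')\big)^2=\|xy^T-x'y'^T\|_F^2.
\end{equation}

\begin{definition}[The Bell Lookup Problem]
Alice has $(x,a)$ and Bob has $(y,b)$, where $x,y\in\{-1,1\}^N$ and $a,b\in\{-1,1\}^{N^2}$. Let
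\[ F(x,a,y,b):=\begin{cases}1&\text{if }\bell(x,a,y,b)\ge 1/20,\\ -1&\text{if }\bell(x,a,y,b)\le -1/20,\\ \text{undefined}&\text{otherwise.}\end{cases} \]
Let $F^{(k)}$ be the product of the values of $F$ on $k$ separate instances. It is defined when all $k$ values are defined.
\end{definition}

\subsection{The Hard Distributions}

Let
\[ h(v):=\tfrac14\big(e^{-1/2}-\cos v\big),\qquad\text{so that }|h(v)|\le\tfrac12\text{ for all }v\in\R. \]
We treat $k$ instances together. Let $\mathcal E:=[k]\times(\F_2^n\times\F_2^n)$ index the entries of the $k$ tables. For $e=(j,w)\in\mathcal E$, let $W_e$ be the $kN\times kN$ matrix that has $W_w$ as its $j$-th diagonal block and is zero elsewhere. Then
\begin{equation}\label{eq:orth}
\|W_e\|=1\qquad\text{and}\qquad\tr(W_eW_{e'}^T)=N\cdot\mathbf 1_{e=e'}.
\end{equation}
For $X,Y\in\R^{kN}$ and $S\subseteq\mathcal E$, let $g_e(X,Y):=X^TW_eY/\sqrt N$ and $h_S(X,Y):=\prod_{e\in S}h(g_e(X,Y))$.

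\begin{definition}
For $\sigma\in\{-1,1\}^k$, the distribution $\mu_\sigma$ on $(X,a,Y,b)$ is sampled as follows.
\begin{enumerate}
\item Sample $X,Y\sim\gamma_{kN}$ and a uniform $a\in\{-1,1\}^{\mathcal E}$, independently.
\item For each $e=(j,w)$, independently sample $z_e\in\{-1,1\}$ with mean $\sigma_jh(g_e(X,Y))$, and let $b_e:=a_ez_e$.
\end{enumerate}
The corresponding inputs are $(\sgn X,a)$ for Alice and $(\sgn Y,b)$ for Bob, with signs taken coordinatewise.
\end{definition}

\begin{lemma}\label{lem:promise}
Under $\mu_\sigma$, with probability at least $1-ke^{-\Omega(N)}$, the value of $F$ on the $j$-th instance is $\sigma_j$ for every $j\in[k]$.
\end{lemma}

The proof is in the appendix.

\subsection{The Expansion of a Rectangle}

We allow fractional rectangles. A \emph{rectangle} is a pair of measurable functions $A,B:\R^{kN}\times\{-1,1\}^{\mathcal E}\to[0,1]$. Let $\alpha,\beta$ be their means under the product of the Gaussian and uniform measures. For $S\subseteq\mathcal E$, let $A_S(X):=\E_a[A(X,a)\prod_{e\in S}a_e]$ for uniform $a$, and define $B_S(Y)$ in the same way.

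\begin{definition}
With $X,Y\sim\gamma_{kN}$ independent, let
\[ \Delta_S(A,B):=\E\big[A_S(X)B_S(Y)h_S(X,Y)\big],\qquad L_m(A,B):=\sum_{|S|=m}|\Delta_S(A,B)|. \]
\end{definition}

The density of $\mu_\sigma$ with respect to the product measure is $\prod_{e=(j,w)}\big(1+\sigma_jh(g_e(X,Y))a_eb_e\big)$. Multiplying out, we get
\begin{equation}\label{eq:expand}
\E_{\mu_\sigma}[A(X,a)B(Y,b)]=\alpha\beta+\sum_{S\ne\emptyset}\Big(\prod_{(j,w)\in S}\sigma_j\Big)\Delta_S(A,B).
\end{equation}

\section{The Main Result}

\begin{theorem}\label{thm:main}
Let $k,c,r\ge1$ be integers, and assume that $\eta:=200\,c^{3/2}/\sqrt N\le1/2$. Then every rectangle $(A,B)$ satisfies
\[ \sum_{m\ge r}L_m(A,B)\le 2\eta^r\alpha\beta+2^{1-c}. \]
\end{theorem}

\begin{corollary}\label{cor:main}
Under the same hypothesis:
\begin{enumerate}
\item For every $\sigma$, we have $\big|\E_{\mu_\sigma}[AB]-\alpha\beta\big|\le2\eta\,\alpha\beta+2^{1-c}$.
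\item For uniform $\sigma$, we have $\big|\E_\sigma\big[\sigma_1\cdots\sigma_k\,\E_{\mu_\sigma}[AB]\big]\big|\le2\eta^k\alpha\beta+2^{1-c}$.
\end{enumerate}
\end{corollary}

\subsection{Applications to Quantum versus Classical Separations}

\paragraph*{Partial Functions}

\begin{theorem}\label{thm:partial}
There is a two-round prepare-and-send protocol that computes $F$ with probability at least $\frac12+\frac1{40}$, in which each player sends $\log N$ qubits, the referee announces $2\log N$ bits, and each player replies with one bit. In particular, $F$ has a two-round prepare-and-send protocol of cost $O(\log N)$. Every randomized protocol for $F$ has cost $\Omega(N^{1/3})$.
\end{theorem}

\begin{theorem}\label{thm:xor}
$F^{(k)}$ has a two-round prepare-and-send protocol of cost $O(k\log(2k)\log N)$. For an absolute constant $K$, every randomized protocol of cost $d$ for $F^{(k)}$ has worst-case success probability at most
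\[ \frac12+\left(\frac{K(d+k\log N)^3}{N}\right)^{k/2}. \]
\end{theorem}

For example, when $k=\mathrm{polylog}(N)$, the quantum cost is polylogarithmic, and classical protocols of cost $N^{0.3}$ have advantage $N^{-\Omega(k)}$.

\paragraph*{Total Functions}

\begin{theorem}\label{thm:total}
There is a total Boolean function $G$ on $\mathrm{poly}(N)$ bits that has a three-round prepare-and-send protocol of cost $O(\log^2N\log\log N)$, such that every randomized protocol for $G$ has cost $\Omega(N^{1/3})$.
\end{theorem}

None of these quantum protocols uses shared randomness.

\section{Gaussian Vectors with Complex Correlations}

\begin{lemma}\label{lem:complex}
Let $q\ge1$ and $p=1+1/q$. Let $\Lambda\in\C^{D\times D}$ satisfy $\|\Lambda\|\le\frac1{10q}$, and let $\tau:=\|\Lambda\|^2\|\Lambda\|_F^2$. Then, for bounded measurable $f_1,f_2$ and independent $X,Y\sim\gamma_D$,
\[ \left|\E\Big[f_1(X)f_2(Y)\,e^{X^T\Lambda Y-\frac12\tr(\Lambda\Lambda^T)}\Big]\right|\le2e^{28q\tau}\,\|f_1\|_p\|f_2\|_p. \]
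\end{lemma}

For $\Gamma\in\C^{D\times D}$ with $\|\Gamma\|<1/4$, let
\[ P:=(I-\Gamma\Gamma^T)^{-1}-I,\qquad P':=(I-\Gamma^T\Gamma)^{-1}-I, \]
and define
\[ M_\Gamma(X,Y):=\exp\Big(\tfrac12\tr\log(I+P)+X^T\Gamma(I-\Gamma^T\Gamma)^{-1}Y-\tfrac12X^TPX-\tfrac12Y^TP'Y\Big), \]
where the logarithm is given by its power series. The matrices $P,P'$ are symmetric and have equal traces.

\begin{claim}\label{clm:mehler}
For complex-valued $\phi_1,\phi_2\in L^2(\gamma_D)$ and independent $X,Y\sim\gamma_D$,
\[ \big|\E[\phi_1(X)\phi_2(Y)M_\Gamma(X,Y)]\big|\le\sum_{j\ge0}\|\Gamma\|^j\,\|\phi_1^{=j}\|_2\,\|\phi_2^{=j}\|_2. \]
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:mehler}]
Suppose first that $\Gamma$ is real. Block inversion shows that $M_\Gamma$ is the density, with respect to $\gamma_{2D}$, of the centered Gaussian with covariance $\left(\begin{smallmatrix}I&\Gamma\\ \Gamma^T&I\end{smallmatrix}\right)$. So \eqref{eq:mehler} gives
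\begin{equation}\label{eq:continued}
\E[\phi_1(X)\phi_2(Y)M_\Gamma(X,Y)]=\sum_{j\ge0}\big(\phi_1^{[j]}\big)^T\Gamma^{\otimes j}\phi_2^{[j]}.
\end{equation}
On the complex ball $\|\Gamma\|<1/4$ we have $\|\Gamma(I-\Gamma^T\Gamma)^{-1}\|\le4/15$ and $\|P\|,\|P'\|\le1/15$. Hence $|M_\Gamma|\le C_D\,e^{(|X|^2+|Y|^2)/6}$ for a constant $C_D$, and this bound lies in $L^2(\gamma_{2D})$. So the left side of \eqref{eq:continued} is holomorphic in $\Gamma$ on this ball. The right side is a uniformly convergent series of polynomials, so it is holomorphic too. The two sides agree at real points, and therefore on the whole ball. The claim follows since $\|\Gamma^{\otimes j}\|=\|\Gamma\|^j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complex}]
We first choose $\Gamma$ so that the cross term of $M_\Gamma$ is $X^T\Lambda Y$. Let $u(t):=\sum_{j\ge0}(-1)^jC_jt^j$, where $C_j$ are the Catalan numbers. This series satisfies $u+tu^2=1$, and $\sum_jC_j4^{-j}=2$. Let
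\[ \Gamma:=\Lambda\,u(\Lambda^T\Lambda)=u(\Lambda\Lambda^T)\,\Lambda. \]
Then $\|\Gamma\|\le2\|\Lambda\|\le\frac1{5q}$. From $1-tu^2=u$ we get $I-\Gamma^T\Gamma=u(\Lambda^T\Lambda)$ and $I-\Gamma\Gamma^T=u(\Lambda\Lambda^T)$. Using also $1/u-1=tu$ and $tu+(tu)^2=t$, we obtain
\[ \Gamma(I-\Gamma^T\Gamma)^{-1}=\Lambda,\qquad P=\Gamma\Lambda^T,\qquad P'=\Lambda^T\Gamma,\qquad P+P^2=\Lambda\Lambda^T. \]
In particular,
\begin{equation}\label{eq:Pbounds}
\|P\|,\|P'\|\le\frac1{50q^2}\qquad\text{and}\qquad\|P\|_F^2,\|P'\|_F^2\le4\tau.
\end{equation}
Let $\omega_1(X):=e^{(X^TPX-\tr P)/2}$ and $\omega_2(Y):=e^{(Y^TP'Y-\tr P')/2}$. Comparing exponents,
\begin{equation}\label{eq:factor}
e^{X^T\Lambda Y-\frac12\tr(\Lambda\Lambda^T)}=e^{\kappa}\,\omega_1(X)\,\omega_2(Y)\,M_\Gamma(X,Y),
\end{equation}
where $\kappa:=\frac12\tr\big(P-\log(I+P)\big)-\frac12\tr P^2$. For $j\ge2$ we have $|\tr P^j|\le\|P\|^{j-2}\|P\|_F^2$. It follows that $|\kappa|\le\|P\|_F^2\le4\tau$.

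Next we bound $\omega_1$ and $\omega_2$. For a standard normal $Z$ and real $|s|\le1/2$,
\[ \E\big[e^{s(Z^2-1)/2}\big]=e^{-s/2}(1-s)^{-1/2}\le e^{s^2/2}. \]
The function $|\omega_1|$ depends only on the real symmetric matrix $\operatorname{Re}P$. We diagonalize this matrix and apply the last inequality with $s$ equal to $6q$ times each eigenvalue, which \eqref{eq:Pbounds} allows. This gives $\|\omega_1\|_{6q}\le e^{3q\|P\|_F^2}\le e^{12q\tau}$. The same bound holds for $\omega_2$.

Let $\phi_i:=f_i\omega_i$, which lies in $L^2(\gamma_D)$, and let $p_1:=1+\frac1{2q}$. Since
\[ \frac1{p_1}-\frac1p=\frac{q}{(2q+1)(q+1)}\ge\frac1{6q}, \]
H\"older's inequality gives $\|\phi_i\|_{p_1}\le e^{12q\tau}\|f_i\|_p$. By \eqref{eq:hyper}, $\|\phi_i^{=j}\|_2\le(2q)^{j/2}e^{12q\tau}\|f_i\|_p$. Now \eqref{eq:factor} and Claim~\ref{clm:mehler} bound the quantity in the lemma by
\[ e^{4\tau}e^{24q\tau}\|f_1\|_p\|f_2\|_p\sum_{j\ge0}(2q\|\Gamma\|)^j. \]
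Since $2q\|\Gamma\|\le2/5$, the sum is at most $2$.
\end{proof}

\section{Analysis of a Single Set of Outcomes}

\begin{lemma}\label{lem:single}
Let $S\subseteq\mathcal E$ have size $m\ge1$. Let $q\ge1$ and $p=1+1/q$, and assume that $mq^{3/2}\le\sqrt N/200$. Then, for bounded measurable $f_1,f_2$ and independent $X,Y\sim\gamma_{kN}$,
\[ \big|\E[f_1(X)f_2(Y)h_S(X,Y)]\big|\le\Big(100\,m\sqrt{q/N}\Big)^m\|f_1\|_p\|f_2\|_p. \]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:single}]
Define $L>0$ by $L^2=\frac{1}{100m}\sqrt{N/q}$. The hypothesis implies that $L^2\ge2$. For $\lambda\in\C^S$, let $\Lambda:=N^{-1/2}\sum_{e\in S}\lambda_eW_e$. By \eqref{eq:orth}, we have $\tr(\Lambda\Lambda^T)=\sum_e\lambda_e^2$, and so
\[ \Psi(\lambda):=\E\Big[f_1(X)f_2(Y)\prod_{e\in S}e^{\lambda_eg_e(X,Y)-\lambda_e^2/2}\Big]=\E\Big[f_1(X)f_2(Y)\,e^{X^T\Lambda Y-\frac12\tr(\Lambda\Lambda^T)}\Big]. \]
Since $f_1,f_2$ are bounded, $\Psi$ is holomorphic on the open set where $\|\Lambda\|<1$.

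Suppose that $|\lambda_e|\le L$ for all $e\in S$. By \eqref{eq:orth} and the hypothesis,
\[ \|\Lambda\|^2\le\frac{m^2L^2}{N}=\frac{m}{100\sqrt{qN}}\le\frac1{100q^2},\qquad \|\Lambda\|^2\|\Lambda\|_F^2\le\frac{m^3L^4}{N}=\frac{m}{10^4q}. \]
So Lemma~\ref{lem:complex} applies on this entire polydisc and gives
\begin{equation}\label{eq:polydisc}
|\Psi(\lambda)|\le2e^{m/100}\|f_1\|_p\|f_2\|_p.
\end{equation}

For a function $\varphi$ of one complex variable, let $\mathcal D\varphi:=\varphi(0)-\frac12\varphi(\mathrm i)-\frac12\varphi(-\mathrm i)$. For $\varphi(\lambda)=e^{\lambda v-\lambda^2/2}$ we get $\mathcal D\varphi=1-e^{1/2}\cos v=4e^{1/2}h(v)$. Applying $\mathcal D$ in each of the $m$ variables of $\Psi$ therefore gives
\[ \mathcal D^{\otimes m}\Psi=(4e^{1/2})^m\,\E[f_1(X)f_2(Y)h_S(X,Y)]. \]
If $\varphi$ is holomorphic near the disc of radius $L$, then by Cauchy's formula
\[ \mathcal D\varphi=\frac1{2\pi\mathrm i}\oint_{|\zeta|=L}\frac{\varphi(\zeta)}{\zeta(\zeta^2+1)}\,d\zeta,\qquad\text{so}\qquad|\mathcal D\varphi|\le\frac{1}{L^2-1}\max_{|\zeta|=L}|\varphi|\le\frac2{L^2}\max_{|\zeta|=L}|\varphi|. \]
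We use this once for each variable, and then use \eqref{eq:polydisc}. This yields
\[ \big|\E[f_1(X)f_2(Y)h_S(X,Y)]\big|\le2\left(\frac{e^{1/100}}{2e^{1/2}L^2}\right)^m\|f_1\|_p\|f_2\|_p\le L^{-2m}\|f_1\|_p\|f_2\|_p, \]
as required.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{claim}\label{clm:level}
For $q\ge1$ and $p=1+1/q$, we have $\sum_{|S|=m}\|A_S\|_p^2\le q^m\alpha^{2/p}$. The same holds for $B$ and $\beta$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:level}]
For each fixed $X$, inequality \eqref{eq:hyper} on the cube gives $\big(\sum_{|S|=m}A_S(X)^2\big)^{1/2}\le q^{m/2}\|A(X,\cdot)\|_p$. Since $p\le2$, Minkowski's inequality implies that
\[ \Big(\sum_{|S|=m}\|A_S\|_p^2\Big)^{1/2}\le\Big\|\Big(\sum_{|S|=m}A_S^2\Big)^{1/2}\Big\|_p\le q^{m/2}\|A\|_p. \]
Finally, $\|A\|_p\le\alpha^{1/p}$ because $0\le A\le1$.
\end{proof}

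Consider first a level $1\le m\le c$. Let $q:=c/m\ge1$ and $p:=1+1/q$. Then $mq^{3/2}\le c^{3/2}\le\sqrt N/400$, so Lemma~\ref{lem:single} applies to every $S$ of size $m$, with $f_1=A_S$ and $f_2=B_S$. By the Cauchy--Schwarz inequality and Claim~\ref{clm:level},
\[ L_m(A,B)\le\Big(100\,m\sqrt{q/N}\Big)^m q^m(\alpha\beta)^{1/p}\le(\eta/2)^m(\alpha\beta)^{1/p}. \]
Let $\rho:=\alpha\beta+2^{-c}$. Then
\[ (\alpha\beta)^{1/p}\le\rho^{1/p}=\rho\cdot\rho^{-1/(q+1)}\le\rho\cdot2^{c/(q+1)}\le2^m\rho. \]
Hence $L_m(A,B)\le\eta^m\rho$. Since $\eta\le1/2$,
\[ \sum_{r\le m\le c}L_m(A,B)\le2\eta^r\rho\le2\eta^r\alpha\beta+2^{-c}. \]

For the levels $m>c$ we use only $|h_S|\le2^{-|S|}$. By the Cauchy--Schwarz inequality and Parseval's identity,
\[ \sum_{m>c}L_m(A,B)\le2^{-c}\sum_S\|A_S\|_2\|B_S\|_2\le2^{-c}\|A\|_2\|B\|_2\le2^{-c}. \]
Adding the two bounds proves Theorem~\ref{thm:main}.\qed

\subsection{Proof of Corollary~\ref{cor:main}}

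The first item follows from \eqref{eq:expand} and Theorem~\ref{thm:main} with $r=1$. For the second, multiply \eqref{eq:expand} by $\sigma_1\cdots\sigma_k$ and average over $\sigma$. A set $S$ contributes only if it contains an odd number of entries from each of the $k$ tables. Such a set has size at least $k$, so Theorem~\ref{thm:main} with $r=k$ gives the bound.\qed

\section{Applications}

\paragraph*{Quantum Upper Bound}
Alice sends $N^{-1/2}\sum_ix_i|i\rangle$ and Bob sends $N^{-1/2}\sum_jy_j|j\rangle$. The referee applies $n$ parallel \textsc{cnot} gates, which map $|i,j\rangle$ to $|i,i+j\rangle$, and then a Hadamard gate to each qubit of the first register. The amplitude of $|t,s\rangle$ is now
\[ N^{-3/2}\sum_i(-1)^{\langle t,i\rangle}x_iy_{i+s}=\frac{g_{(s,t)}(x,y)}{N}. \]
He measures and announces $w=(s,t)$. The players reply with $a_w$ and $b_w$, and he outputs $a_wb_w$. The expected output is exactly $\bell(x,a,y,b)$. So on the domain of $F$ the output is correct with probability at least $\frac12+\frac1{40}$.

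The majority of $O(\log(1/\delta))$ parallel runs has error at most $\delta$. For $F^{(k)}$, we do this for all $k$ instances in parallel, with $\delta=\frac1{10k}$. This proves the upper bounds in Theorems~\ref{thm:partial} and~\ref{thm:xor}.

\subsection{Separations for Partial Functions}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:partial} and~\ref{thm:xor}]
Let $c:=d+kn+1$ and $\eta:=200\,c^{3/2}/\sqrt N$. If $\eta>1/2$, the bound in Theorem~\ref{thm:xor} is trivial for large enough $K$. So assume that $\eta\le1/2$. In particular, $kn\le N^{1/3}$.

Let $C$ be a deterministic protocol of cost $d$ with outputs in $\{-1,1\}$. As a function of $(X,a,Y,b)$, it is a signed sum of at most $2^d$ rectangles, whose values $\alpha\beta$ add up to $1$. Summing the second item of Corollary~\ref{cor:main} over these rectangles gives
\[ \big|\E_\sigma\big[\sigma_1\cdots\sigma_k\,\E_{\mu_\sigma}[C]\big]\big|\le2\eta^k+2^{d+1-c}=2\eta^k+N^{-k}\le3\eta^k. \]
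By averaging over the coins, a randomized protocol of cost $d$ outputs $\sigma_1\cdots\sigma_k$ with probability at most $\frac12+\frac32\eta^k$. By Lemma~\ref{lem:promise}, this product is the value of $F^{(k)}$ except with probability $ke^{-\Omega(N)}\le N^{-k}\le\frac12\eta^k$. So the worst-case success probability is at most $\frac12+2\eta^k$. This proves Theorem~\ref{thm:xor}. For $k=1$, success probability $2/3$ forces $d=\Omega(N^{1/3})$, which proves Theorem~\ref{thm:partial}.
\end{proof}

\subsection{A Separation for a Total Function}

The construction follows~\cite{G26a,L26}. Take $k=n$ instances of $F$, so that there are $N$ possible answer vectors. Let $\xi$ and $\zeta$ be Alice's and Bob's parts of these instances, written as vectors over $\F_2$.

Fix a circuit over $\F_2$, with addition, multiplication and constant gates, that on input $(\xi,\zeta)$ outputs a flag and a vector $\ell(\xi,\zeta)\in\{-1,1\}^n$. The flag is $1$ exactly when all $n$ instances are in the domain of $F$, and in that case $\ell(\xi,\zeta)$ lists their values. Since $N^3\cdot\bell$ is an integer that can be computed in polynomial time, there is such a circuit with $M=\mathrm{poly}(N)$ wires, counting the inputs. Let $v(\xi,\zeta)\in\F_2^M$ list the values of all wires, and let $\Pi(\xi,\zeta):=v(\xi,\zeta)v(\xi,\zeta)^T$.

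\begin{definition}
In addition to $\xi$ and $\zeta$, Alice holds a matrix $U_\ell\in\F_2^{M\times M}$ and Bob holds a matrix $V_\ell\in\F_2^{M\times M}$ for each $\ell\in\{-1,1\}^n$. The total function $G$ accepts if and only if the flag is $1$ and $U_\ell+V_\ell=\Pi(\xi,\zeta)$ for $\ell=\ell(\xi,\zeta)$.
\end{definition}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:total}]
In the first two rounds, run the protocol for $F$ on each instance, with error $\frac1{10n}$. This costs $O(n^2\log n)$ and gives the referee a vector $\ell$. If the flag is $1$, then $\ell=\ell(\xi,\zeta)$ with probability at least $9/10$.

Let $\Pi:=U_\ell+V_\ell$, and let $\pi$ be its diagonal. In the third round the referee tests two conditions:
\begin{enumerate}
\item $\Pi=\pi\pi^T$.
\item The vector $\pi$ agrees with $(\xi,\zeta)$ on the input wires, is correct on the constant gates, and shows flag $1$ and vector $\ell$ on the output wires. A gate $o$ with input wires $i,j$ has $\pi_o=\pi_i+\pi_j$ if it adds, and $\pi_o=\Pi_{ij}$ if it multiplies.
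\end{enumerate}
Both conditions hold if and only if $G$ accepts and $\ell=\ell(\xi,\zeta)$.

The second condition is a system of affine equations in $(\xi,\zeta,\Pi)$. A random linear combination of the equations detects a violation with probability $1/2$. For the first condition, the referee checks that $r^T\Pi r'=(r^T\pi)(r'^T\pi)$ for random $r,r'\in\F_2^M$, which detects a violation with probability at least $1/4$. Together these checks use four linear forms in $(\xi,\zeta,\Pi)$, and each form is the sum of a bit known to Alice and a bit known to Bob. A constant number of parallel repetitions reduces the error to $1/20$.

There are only $2^{\mathrm{poly}(N)}$ choices of the inputs and $\ell$. By Newman's argument~\cite{N}, the coins of the test can therefore be drawn from a fixed list of size $\mathrm{poly}(N)$, with error at most $1/10$. The referee broadcasts $\ell$ and a random index into this list, and each player replies with $O(1)$ bits. The referee accepts if all checks pass. The total error is at most $1/5$.
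\end{proof}

For the lower bound, we define two distributions. In both, $\sigma\in\{-1,1\}^n$ is uniform and $(\xi,\zeta)$ is obtained from a sample of $\mu_\sigma$. Under $\nu_0$, all the matrices $U_\ell,V_\ell$ are uniform and independent. Under $\nu_1$, they are uniform subject to $U_\sigma+V_\sigma=\Pi(\xi,\zeta)$. Let $c:=\lfloor N^{1/3}/800\rfloor$, so that $\eta\le1/100$.

\begin{claim}\label{clm:corruption}
Every combinatorial rectangle $R$ of inputs to $G$ satisfies $\nu_1(R)\ge0.8\,\nu_0(R)-2^{3-c}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:corruption}]
The \emph{fiber} of $(X,a)$ is the set of arrays $(U_\ell)_\ell$ that complete $(\sgn X,a)$ to a row of $R$. Let $A(X,a)$ be its density. Define Bob's fibers and $B(Y,b)$ in the same way. By the first item of Corollary~\ref{cor:main},
\begin{equation}\label{eq:nu0}
\nu_0(R)=\E_\sigma\E_{\mu_\sigma}[AB]\le1.02\,\alpha\beta+2^{1-c}.
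\end{equation}

Call $\ell$ \emph{good} for $(X,a)$ if $A(X,a)\ge2^{-c}$ and, for a uniform array in the fiber, $U_\ell$ is within total variation distance $1/20$ of uniform. Suppose that $A(X,a)\ge2^{-c}$. By subadditivity of entropy, the relative entropies of the $U_\ell$ from uniform add up to at most $c$ nats. By Pinsker's inequality, each $\ell$ that is not good contributes at least $1/200$. So at most $200c$ values of $\ell$ are not good.

Let $A^\ell(X,a)$ equal $A(X,a)$ when $\ell$ is good for $(X,a)$, and $0$ otherwise, and let $\alpha_\ell$ be its mean. Define goodness for Bob, $B^\ell$ and $\beta_\ell$ analogously. The pairs on which $A<2^{-c}$ or $B<2^{-c}$ contribute at most $2^{1-c}$ to $\alpha\beta$. Hence
\begin{equation}\label{eq:good}
\E_\sigma[\alpha_\sigma\beta_\sigma]\ge\Big(1-\frac{400c}N\Big)\big(\alpha\beta-2^{1-c}\big).
\end{equation}

Now fix $\sigma,X,a,Y,b$ such that $\sigma$ is good for both players. Let $\theta_1$ and $\theta_2$ be the densities of $U_\sigma$ and $V_\sigma$ in the two fibers, relative to the uniform distribution. The conditional probability of $R$ under $\nu_1$ is
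\[ A(X,a)\,B(Y,b)\cdot\E_T\big[\theta_1(T)\,\theta_2(T+\Pi(\xi,\zeta))\big], \]
where $T$ is a uniform matrix. For $s,s'\ge0$ we have $ss'\ge1-(1-s)_+-(1-s')_+$. Also, $\E[(1-\theta_i)_+]\le1/20$ by goodness. So the last expectation is at least $0.9$.

We average this bound and apply Corollary~\ref{cor:main} to the rectangle $(A^\sigma,B^\sigma)$, separately for each $\sigma$. Together with \eqref{eq:good}, this gives, for large $N$,
\[ \nu_1(R)\ge0.9\,\E_\sigma\E_{\mu_\sigma}[A^\sigma B^\sigma]\ge0.9\big(0.98\,\E_\sigma[\alpha_\sigma\beta_\sigma]-2^{1-c}\big)\ge0.85\,\alpha\beta-2^{2-c}. \]
Comparing with \eqref{eq:nu0} proves the claim.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:total}]
Under $\nu_0$, the function $G$ accepts with probability at most $2^{-M^2}$. Under $\nu_1$, it accepts with probability $1-o(1)$, by Lemma~\ref{lem:promise}. Take a randomized protocol for $G$ of cost $d$. Summing Claim~\ref{clm:corruption} over its rejecting rectangles, and averaging over its coins, we get
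\[ \tfrac13+o(1)\ge0.8\big(\tfrac23-o(1)\big)-2^{d+3-c}. \]
Therefore $d\ge c-O(1)=\Omega(N^{1/3})$.
\end{proof}

\begin{thebibliography}{BCWW01}

\bibitem[A10]{A10} Scott Aaronson: BQP and the Polynomial Hierarchy. STOC 2010.

\bibitem[ABK16]{ABK} Scott Aaronson, Shalev Ben-David, Robin Kothari: Separations in Query Complexity Using Cheat Sheets. STOC 2016.

\bibitem[ADGG26]{ADGG} Ryan Anselm, Michelle Ding, Dar Gilboa, Sabee Grewal: Optimal and Verifiable Quantum Advantages in Communication Complexity. arXiv:2610.05585.

\bibitem[ABB+16]{ABB} Anurag Anshu, Aleksandrs Belovs, Shalev Ben-David, Mika G\"o\"os, Rahul Jain, Robin Kothari, Troy Lee, Miklos Santha: Separations in Communication Complexity Using Cheat Sheets and Information Complexity. FOCS 2016.

\bibitem[BJK04]{BJK} Ziv Bar-Yossef, T. S. Jayram, Iordanis Kerenidis: Exponential Separation of Quantum and Classical One-Way Communication Complexity. STOC 2004.

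\bibitem[BBC+19]{BBCGI} Dan Boneh, Elette Boyle, Henry Corrigan-Gibbs, Niv Gilboa, Yuval Ishai: Zero-Knowledge Proofs on Secret-Shared Data via Fully Linear PCPs. CRYPTO 2019.

\bibitem[BCWW01]{BCWW} Harry Buhrman, Richard Cleve, John Watrous, Ronald de Wolf: Quantum Fingerprinting. Phys. Rev. Lett. 87 (2001).

\bibitem[DGH+25]{DGH} Alexander M. Dalzell et al.: A Distillation-Teleportation Protocol for Fault-Tolerant QRAM. 2025.

\bibitem[G16]{G16} Dmitry Gavinsky: Entangled Simultaneity versus Classical Interactivity in Communication Complexity. STOC 2016.

\bibitem[G19]{G19} Dmitry Gavinsky: Quantum versus Classical Simultaneity in Communication Complexity. IEEE Trans. Inf. Theory 65 (2019).

\bibitem[G20]{G20} Dmitry Gavinsky: Bare Quantum Simultaneity versus Classical Interactivity in Communication Complexity. STOC 2020.

\bibitem[G26a]{G26a} Dmytro Gavinsky: On the Quantum Communication Complexity of Total Functions. arXiv:2608.18784.

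\bibitem[G26b]{G26b} Dmytro Gavinsky: Asymptotic Advantage of Quantum One-Way and SMP Communication for Total Functions. arXiv:2611.07318.

\bibitem[GKK+08]{GKKRW} Dmitry Gavinsky, Julia Kempe, Iordanis Kerenidis, Ran Raz, Ronald de Wolf: Exponential Separation for One-Way Quantum Communication Complexity, with Applications to Cryptography. SIAM J. Comput. 38 (2008).

\bibitem[GRT19]{GRT} Uma Girish, Ran Raz, Avishay Tal: Quantum versus Randomized Communication Complexity, with Efficient Players. arXiv:1911.02218.

\bibitem[GRZ20]{GRZ} Uma Girish, Ran Raz, Wei Zhan: Lower Bounds for XOR of Forrelations. arXiv, July 2020.

\bibitem[GGJL25]{GGJL} Mika G\"o\"os, Tom Gur, Siddhartha Jain, Jiawei Li: Quantum Communication Advantage in TFNP. STOC 2025.

\bibitem[J97]{J} Svante Janson: Gaussian Hilbert Spaces. Cambridge University Press, 1997.

\bibitem[KR11]{KR} Bo'az Klartag, Oded Regev: Quantum One-Way Communication Can Be Exponentially Stronger than Classical Communication. STOC 2011.

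\bibitem[L01]{Led} Michel Ledoux: The Concentration of Measure Phenomenon. American Mathematical Society, 2001.

\bibitem[LG26]{L26} Fran\c{c}ois Le Gall: Improved Separations between Quantum and Classical Communication Complexity of Total Functions. arXiv:2609.16726.

\bibitem[LCQ12]{LCQ} Hoi-Kwong Lo, Marcos Curty, Bing Qi: Measurement-Device-Independent Quantum Key Distribution. Phys. Rev. Lett. 108 (2012).

\bibitem[N91]{N} Ilan Newman: Private vs. Common Random Bits in Communication Complexity. Inf. Process. Lett. 39 (1991).

\bibitem[O'D14]{OD} Ryan O'Donnell: Analysis of Boolean Functions. Cambridge University Press, 2014.

\bibitem[R99]{R99} Ran Raz: Exponential Separation of Quantum and Classical Communication Complexity. STOC 1999.

\bibitem[W26]{W26} Chengu Wang: Tight Bounds on the Randomized Communication Complexity of Vector-in-Subspace. arXiv:2610.30052.

\end{thebibliography}

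\appendix
\section{The Hard Distributions Satisfy the Promise}

By a union bound, it suffices to prove Lemma~\ref{lem:promise} for $k=1$. Let $Z=(X,Y)\sim\gamma_{2N}$, $x=\sgn X$ and $y=\sgn Y$. Define
\[ T(Z):=\frac1{N^2}\sum_wg_w(x,y)^2\,h(g_w(X,Y)). \]

\begin{claim}\label{clm:T}
With probability $1-e^{-\Omega(N)}$, we have $T(Z)\ge0.055$.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:promise} from Claim~\ref{clm:T}]
Fix $Z$ with $T(Z)\ge0.055$, and let $p_w:=g_w(x,y)^2/N^2$. Then $\sigma\cdot\bell(x,a,y,b)=\sum_wp_w\sigma z_w$ is a sum of independent terms, with mean $T(Z)$. Since $\sum_wp_w=1$ and $p_w\le1/N$, we have $\sum_wp_w^2\le1/N$. By Hoeffding's inequality, the sum is below $1/20$ with probability at most $e^{-(0.005)^2N/2}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:T}]
For a constant $J$ to be chosen, let
\[ \psi(u,v):=\min(u^2,J)\,(1+h(v)),\qquad T_0(Z):=\frac1{N^2}\sum_w\psi\big(g_w(x,y),g_w(X,Y)\big). \]
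The function $\psi$ is bounded and Lipschitz. Since $1+h\ge0$ and $\sum_wg_w(x,y)^2=N^2$, we have $T\ge T_0-1$.

We first estimate the mean of $T_0$. For each $w$, the pair $(g_w(x,y),g_w(X,Y))$ is a normalized sum of $N$ independent copies of $(\sgn(X_1Y_1),X_1Y_1)$. By the central limit theorem, it converges in distribution to a jointly Gaussian pair $(G_1,G_2)$ with standard marginals and correlation $\E|X_1Y_1|=2/\pi$. We have $\E[\cos G_2]=e^{-1/2}$ and $\E[G_2^2\cos G_2]=0$. It follows that $\E[G_1^2\cos G_2]=(1-4/\pi^2)e^{-1/2}$, and so
\[ \E\big[G_1^2(1+h(G_2))\big]=1+\frac{e^{-1/2}}{\pi^2}>1.061. \]
We can therefore fix $J$ so that $\E[T_0]\ge1.06$ for all large $N$. Since $T_0\le2J$, the set $\mathcal G:=\{Z':T_0(Z')\ge1.058\}$ has Gaussian measure bounded below by a positive constant.

Let $0<\delta<1$ be a small constant. By Gaussian concentration and the Chernoff bound, the following hold with probability $1-e^{-\Omega(N)}$:
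\begin{enumerate}
\item There is $Z'=(X',Y')\in\mathcal G$ with $|Z-Z'|\le\delta^2\sqrt N$.
\item $|Z|\le2\sqrt N$.
\item At most $2\delta N$ coordinates of $Z$ have absolute value at most $\delta$.
\end{enumerate}
If $Z$ and $Z'$ differ in sign at coordinate $i$, then $|Z_i|\le\delta$ or $|Z_i-Z'_i|\ge\delta$. So they differ in sign at no more than $2\delta N+\delta^2N\le3\delta N$ coordinates. Writing $x'=\sgn X'$ and $y'=\sgn Y'$, we get
\[ \|XY^T-X'Y'^T\|_F=O(\delta^2N)\qquad\text{and}\qquad\|xy^T-x'y'^T\|_F=O(\sqrt\delta\,N). \]
By \eqref{eq:parseval}, the Lipschitz property of $\psi$ and the Cauchy--Schwarz inequality, $|T_0(Z)-T_0(Z')|=O(\sqrt\delta)$, with a constant that depends only on $J$. For small enough $\delta$ this is at most $0.003$. Then $T(Z)\ge T_0(Z)-1\ge0.055$.
\end{proof}

\end{document}
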